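# Non-vanishing of quadratic twists of symplectic $L$-functions of degree four

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Pi$ be a cuspidal representation of $\mathrm{GL}_4$ of symplectic type over a number field, such as the transfer of a paramodular newform of general type. We prove that if one quadratic twist of $\Pi$ has root number $+1$, then infinitely many quadratic twists have non-zero central value. We prove the same simultaneously for two cusp forms on $\mathrm{PGL}_2$. Both results follow from a local–global principle for Whittaker models on the metaplectic group $\mathrm{Mp}_4$. As an application, we determine when the sums of fundamental Fourier coefficients in Böcherer's conjecture are non-zero infinitely often, for tempered paramodular newforms of arbitrary level.

## 1. Introduction

Marzec [Ma], following Saha [Sa], proved that a paramodular newform $\mathbf f$ of odd square-free level has infinitely many non-zero Fourier coefficients $a(T)$ of fundamental discriminant. See [BD, AD] for later results of this kind. Such a theorem shows that $\sum_T\Lambda(T)a(T)\neq0$ for some class group character $\Lambda$, but it gives no control over $\Lambda$.

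The sums in Böcherer's conjecture, and in its paramodular version [RT], are those with $\Lambda$ trivial or quadratic. By Furusawa and Morimoto [FM], they are governed by products
$$L(\tfrac12,\mathbf f\otimes\chi_{D_1})\,L(\tfrac12,\mathbf f\otimes\chi_{D_2})$$
of twisted spinor $L$-values. To know that these sums are ever non-zero, one needs non-vanishing of quadratic twists in degree four.

### Previous results

- In degree two, non-vanishing of quadratic twists is due to Waldspurger [Wa] and Friedberg–Hoffstein [FH]. For degree three see [BFH, CD].
- For cuspidal representations of $\mathrm{GL}_4$ over $\mathbb Q$, Radziwiłł and Yang [RY] found infinitely many Dirichlet characters with non-zero twisted central value. The order of these characters is not controlled. Gan and Ichino [GI, §1] describe the quadratic problem in higher rank as "a very difficult question in analytic number theory".
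- Hoffstein and Kontorovich [HK, §1.4] asked whether two forms on $\mathrm{GL}_2$, each with root number $+1$, have a common quadratic twist with both central values non-zero. The results of Munshi [Mu] and Kriz–Nordentoft [KN] produce many such twists once one is given. For two elliptic curves over $\mathbb Q$, simultaneous non-vanishing is deduced in [Go] from Goldfeld's conjecture, a proof of which was announced in 2026 (see [OA]).

### New results

Let $F$ be a number field with adele ring $\mathbb A$. Quadratic characters of $F^\times\backslash\mathbb A^\times$ are allowed to be trivial, and $\chi_d$ denotes the character attached to $F(\sqrt d)$.

**Theorem A.** *Let $\Pi$ be either*

1. *a unitary cuspidal representation of $\mathrm{GL}_4(\mathbb A)$ such that $L(s,\Pi,\wedge^2)$ has a pole at $s=1$, or*
2. *a sum $\Pi_1\boxplus\Pi_2$ of two distinct cuspidal representations of $\mathrm{PGL}_2(\mathbb A)$.*

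*Let $\chi_0$ be a quadratic character such that $\varepsilon(\frac12,\Pi_i\otimes\chi_0)=1$ for each cuspidal summand $\Pi_i$ of $\Pi$. Let $S$ be any finite set of places. Then there are infinitely many quadratic characters $\chi$ with $\chi_v=\chi_{0,v}$ for all $v\in S$ and*
$$L(\tfrac12,\Pi\otimes\chi)\neq0 .$$

Thus root numbers are the only obstruction. There is no hypothesis on the field, the ramification or the archimedean type, and temperedness is not assumed.

In case 2 the conclusion is $L(\frac12,\Pi_1\otimes\chi)L(\frac12,\Pi_2\otimes\chi)\ne0$. This answers the question of Hoffstein and Kontorovich for all cusp forms with trivial central character, including Maass and Hilbert forms. Case 1 covers spinor $L$-functions of general type on $\mathrm{PGSp}_4$, the $L$-functions of the modular abelian surfaces in the paramodular conjecture, and cuspidal symmetric cubes from $\mathrm{PGL}_2$.

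Theorem A comes from the following local–global principle. The terminology is defined in §2.

**Theorem B.** *Let $\sigma$ be an irreducible genuine cuspidal representation of $\mathrm{Mp}_4(\mathbb A)$. Let $S$ be a finite set of places containing the archimedean ones. Assume that*

1. *for $v\in S$, the representation $\sigma_v$ is $1$-generic;*
2. *for $v\notin S$, it is a quotient of a principal series $I(\mu_1,\mu_2)$ with $|\mu_i|=|\cdot|^{s_i}$ and $|s_i|<\frac12$.*

*Then $\sigma$ is globally $d$-generic for some $d\in F^\times$ that is a square in $F_v$ for every $v\in S$.*

For the application, let $\mathbf f$ be a paramodular newform of weight $k\ge2$ and any level $N$. Assume it is of general type, that is, its transfer $\Pi$ to $\mathrm{GL}_4$ is cuspidal. Its Fourier coefficients $a(T)$ are indexed by matrices $T=\left(\begin{smallmatrix}n&r/2\\ r/2&Nm\end{smallmatrix}\right)>0$.

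Call a pair of fundamental discriminants $D_1>0>D_2$ *admissible* if $\Delta=D_1D_2$ is fundamental and every $p\mid N$ splits in $\mathbb Q(\sqrt\Delta)$. We allow $D_1=1$. Choose $\rho \bmod 2N$ with $\rho^2\equiv\Delta \pmod{4N}$, and put
$$B(D_1,D_2)=\sum_T\chi_{D_1,D_2}(T)\,a(T).$$
Here $T$ runs over the $\Gamma^0(N)$-classes of discriminant $\Delta$ with $r\equiv\rho\pmod{2N}$, and $\chi_{D_1,D_2}$ is the genus character.

**Theorem C.** *Suppose that the automorphic representation of $\mathbf f$ is tempered. (This is automatic for $k\geq3$.)*

1. *If $\varepsilon(\frac12,\Pi)=1$ or $N$ is not a square, then $B(D_1,D_2)\ne0$ for infinitely many admissible pairs. Otherwise all these sums vanish.*
2. *If $L(\frac12,\Pi)\neq0$, then Böcherer's sum $B(1,\Delta)=\sum_Ta(T)$ is non-zero for infinitely many $\Delta$. Otherwise it vanishes for every admissible pair $(1,\Delta)$.*

### The method

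The idea of obtaining a non-vanishing twist from the existence of a metaplectic cusp form is Waldspurger's [Wa]. It works on $\mathrm{Mp}_2$ because every cusp form there has a non-zero Whittaker coefficient. On $\mathrm{Mp}_4$ a cusp form need not have one.

As is familiar from the theory of $\mathrm{GSp}_4$, it suffices to find a non-zero Fourier coefficient indexed by an *isotropic* binary form. These indices are very sparse. Our main observation is that they control all indices that are merely isotropic at the places of $S$.

To see this, take the Fourier–Jacobi coefficient of index $m$. It lives on the linear group $\mathrm{SL}_2$, and its $a$-th Fourier coefficient corresponds to the index $\mathrm{diag}(m,a)$. A local computation shows that its cuspidal constituents are $(-m)$-generic at every place outside $S$. If a constituent is also $(-m)$-generic on $S$, then multiplicity one for $\mathrm{SL}_2$ makes it globally $(-m)$-generic. It therefore contributes to the isotropic index $\mathrm{diag}(m,-m)$.

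We use the standard formalism of Fourier–Jacobi coefficients and root exchange [Ik, GRS].

Theorem B is independent of Arthur's classification. Theorems A and C use the multiplicity formula of Gan and Ichino. That formula rests on [Ar] and on its extension to non-split odd orthogonal groups [Is]. For the results assumed in [Ar], see [AGIKMS] and the recent preprint [HD] on the twisted weighted fundamental lemma.

## 2. Notation and quoted results

Fix a non-trivial character $\psi$ of $F\backslash\mathbb A$, and use self-dual measures. Put $F_S=\prod_{v\in S}F_v$ and write $\mathbb A=F_S\times\mathbb A^S$. For a group $R$ over $F$, put $[R]=R(F)\backslash R(\mathbb A)$.

Let $G=\mathrm{Sp}_4$, acting on a space with symplectic basis $e_1,e_2,f_1,f_2$. Put
$$M(A)=\begin{pmatrix}A&0\\0&{}^tA^{-1}\end{pmatrix},\qquad 
n(X)=n(z,y,b)=\begin{pmatrix}1&X\\0&1\end{pmatrix}\quad\text{for } X=\begin{pmatrix}z&y\\y&b\end{pmatrix},$$
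$$u(x)=M\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad n_2(b)=n(0,0,b),\qquad \langle t\rangle=M\begin{pmatrix}1&0\\0&t\end{pmatrix}.$$

The group $U=\{n(z,y,b)u(x)\}$ is a maximal unipotent subgroup. Its subgroup $H=\{n(z,y,0)u(x)\}$ is a Heisenberg group, the unipotent radical of the Klingen parabolic. The stabiliser of $e_1$ is $J=H\rtimes \mathrm{SL}_2$. Here $\mathrm{SL}_2$ acts on the span of $e_2,f_2$ and contains $n_2(b)$ and $\langle t\rangle$.

Let $w\in\mathrm{SL}_2(F)$ send $f_2\mapsto e_2$ and $e_2\mapsto-f_2$. Matrix multiplication gives
$$w\,n(z,y,0)\,w^{-1}=n(z,0,0)u(y),\qquad w\,u(x)\,w^{-1}=n(0,-x,0),\tag{1}$$
$$u(x)\,n(z,y,b)\,u(x)^{-1}=n(z+2xy+x^2b,\;y+xb,\;b),\qquad \langle t\rangle u(x)\langle t\rangle^{-1}=u(x/t).\tag{2}$$

The metaplectic double cover splits canonically over $G(F)$ and over unipotent subgroups. For other elements we choose lifts without changing notation. The choice affects only a sign.

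We write $I(\mu_1,\mu_2)$ for the normalised genuine principal series. It is induced from the Siegel parabolic and the principal series $\mu_1\times\mu_2$ of $\mathrm{GL}_2$, twisted by the unitary genuine character given by the Weil index.

Representations are taken on their smooth vectors. At archimedean places these form Fréchet representations of moderate growth, and functionals are required to be continuous.

For $d\in F_v^\times$, a representation of $\mathrm{Mp}_4(F_v)$ is *$d$-generic* if it has a non-zero functional that transforms under $n(z,y,b)u(x)$ by $\psi(x+db)$. For an automorphic form $\varphi$ and $d\in F$, put
$$W_d(\varphi)(g)=\int_{[U]}\varphi\big(n(z,y,b)u(x)g\big)\,\psi(-x-db).$$
For $d\neq0$, a cuspidal representation is *globally $d$-generic* if $W_d$ does not vanish on it.

For $\mathrm{SL}_2$, *$c$-generic* refers to the character $n_2(b)\mapsto\psi(cb)$. We write
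$$f_c(g)=\int_{F\backslash\mathbb A}f(n_2(b)g)\,\psi(-cb)\,db .$$
In both groups, genericity depends only on the square class of the parameter.

Conventions for the Weil representation differ by a fixed rescaling of $\psi$. We use the one under which the theta correspondence matches generic representations of $\mathrm{SO}_5$ with $1$-generic representations of $\mathrm{Mp}_4$. The proof of Theorem B does not depend on this choice.

Let $\Pi$ be as in Theorem A. We say that $\sigma$ *has parameter $\Pi$* if, for almost all $v$, it is the unramified quotient of $I(\mu_1,\mu_2)$, where $\Pi_v$ has Satake parameter $\mu_1\oplus\mu_2\oplus\mu_2^{-1}\oplus\mu_1^{-1}$.

We use four known results.

**(Q1) Existence** (Gan–Ichino [GI, Theorem 1.4 and §4]). *If $\varepsilon(\frac12,\Pi_i)=1$ for every cuspidal summand, there is an irreducible genuine cuspidal $\sigma$ with parameter $\Pi$ such that every $\sigma_v$ is $1$-generic.*

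This $\sigma$ is the member of the global packet attached to the trivial character of every local component group. Its local components are the theta lifts of the generic members of the packets of $\mathrm{SO}_5$, and these lifts are $1$-generic [GGP, §11].

For completeness, here are the sources of the last fact. By [GI, §5], $\sigma_v$ is irreducibly induced from a representation whose parameter has only symplectic summands, so it suffices to treat such parameters. Finite places are treated in [GS, Corollary 9.3], and real discrete series in [ILM]. The only other case is twice a real discrete series parameter. This is the archimedean parameter of a sum of two distinct newforms of equal weight with non-zero central values. It is therefore covered by Furusawa's theorem [Fu] that a generic cuspidal representation of $\mathrm{SO}_5$ with non-zero central value has a globally $1$-generic theta lift.

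**(Q2) Genericity implies non-vanishing** (Ginzburg–Rallis–Soudry [GRS, Chapter 11]; see also [LM, §1]). *If an irreducible genuine cuspidal $\sigma$ has parameter $\Pi$ and is globally $d$-generic, then $L(\frac12,\Pi\otimes\chi_d)\ne0$.*

The cited result says that a globally $1$-generic cuspidal representation whose theta lift to $\mathrm{SO}_3$ vanishes is the descent of an isobaric representation with non-zero central value. In our case the lift vanishes, because no Satake exponent of $\Pi$ has real part $\pm\frac12$ [JS]. For general $d$, replace $\psi(x)$ by $\psi(dx)$. This replaces $\Pi$ by $\Pi\otimes\chi_d$ [GI, Remark 1.3].

**(Q3) Local packets for $\mathrm{SL}_2$** [LL]. *The $\mathrm{GL}_2(F_v)$-conjugates of an infinite-dimensional irreducible representation of $\mathrm{SL}_2(F_v)$ form a packet. For each $c\in F_v^\times$, exactly one member is $c$-generic, and its Whittaker functional is unique up to scalars. If $v$ is finite and the packet has more than one member, then its members are supercuspidal or are constituents of the principal series induced from a non-trivial quadratic character.*

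**(Q4) Multiplicity one for $\mathrm{SL}_2$** (Ramakrishnan [Ra, Theorems 4.1.1 and 4.1.2], with [LL]). *The space $L^2_{\rm cusp}([\mathrm{SL}_2])$ is multiplicity free. Two irreducible constituents that are isomorphic at almost all places lie in the same packet at every place.*

## 3. Three lemmas

Let $\sigma$ and $S$ be as in Theorem B. Write $\sigma=V\otimes\sigma^S$, where $V$ is the component at the places of $S$. A smooth function on $F_S^r$ is understood to be locally constant in the non-archimedean variables.

### 3.1. Vectors with prescribed Fourier components

**Lemma 1.** *Let $E=F_S^r$, with a non-degenerate bilinear pairing $t\cdot x$. Let $\iota$ be an algebraic isomorphism of $E$ onto a unipotent subgroup of $G(F_S)$. Let $\Xi:E\to V$ be smooth and compactly supported. Then there is $\alpha\in V$ such that*
$$\ell(\alpha)=\ell(\Xi(t))$$
*for every $t\in E$ and every functional $\ell$ on $V$ satisfying $\ell\circ\sigma(\iota(x))=\psi(t\cdot x)\,\ell$ for all $x\in E$.*

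*Proof.* Put $\widehat\Xi(x)=\int_E\Xi(t)\psi(-t\cdot x)\,dt$. This function is compactly supported in the non-archimedean variables. In the archimedean variables it decreases rapidly in every seminorm. Since $V$ has moderate growth, the integral
$$\alpha=\int_E\sigma(\iota(x))\,\widehat\Xi(x)\,dx$$
converges in $V$. By Fourier inversion, $\ell(\alpha)=\int_E\psi(t\cdot x)\,\ell(\widehat\Xi(x))\,dx=\ell(\Xi(t))$. ∎

### 3.2. Fourier–Jacobi models of principal series

For $m\neq0$, let $\omega_m$ be the Weil representation of the double cover of $J$ on Schwartz functions in one variable. Both locally and adelically,
$$\begin{aligned}\omega_m(u(x))\Phi(\xi)&=\Phi(\xi+x),\\ 
\omega_m(n(z,y,b))\Phi(\xi)&=\psi\big(m(z+2\xi y+\xi^2b)\big)\Phi(\xi),\\ 
\omega_m(\langle t\rangle)\Phi(\xi)&=\gamma(t)\,|t|^{1/2}\,\Phi(t\xi),\qquad|\gamma(t)|=1.\end{aligned}\tag{3}$$

The next lemma is in the spirit of the local Gan–Gross–Prasad conjecture [GGP, At]. We prove it directly by the method of [BZ].

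**Lemma 2.** *Let $v\notin S$. Let $\tau$ be an infinite-dimensional irreducible unitary representation of $\mathrm{SL}_2(F_v)$. If $\sigma_v\otimes\overline{\omega}_m\otimes\overline\tau$ has a non-zero $J(F_v)$-invariant linear form, then $\tau$ is $(-m)$-generic.*

*Proof.* Suppose that $\tau$ is not $(-m)$-generic. Then its packet has more than one member. By (Q3), every character by which $\langle t\rangle$ acts on the unnormalised Jacquet module of $\overline\tau$ has absolute value $|t|$.

Pull the form back to $I(\mu_1,\mu_2)$. View this representation as a space of sections over the variety of Lagrangian planes, with fibre $\pi=\mu_1\times\mu_2$.

If a Lagrangian contains $e_1$, then $n(z,0,0)$ lies in the unipotent radical of its stabiliser. Hence $n(z,0,0)$ acts trivially on sections over the closed set of such Lagrangians. It acts on $\overline\omega_m\otimes\overline\tau$ by $\psi(-mz)$. So the form is non-zero on the sections with compact support in the open set of Lagrangians not containing $e_1$.

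By Witt's theorem, this open set is a single $J$-orbit. The stabiliser in $J$ of $\mathrm{span}(e_2,f_1)$ is
$$R=\{n(0,y,b)\langle t\rangle\}.$$
The element $n(0,y,b)\langle t\rangle$ acts on this Lagrangian by $\left(\begin{smallmatrix}t&y\\0&1\end{smallmatrix}\right)$.

The group $J$ is unimodular, and $R$ has modulus character $|t|^3$. The normalising factor of the parabolic induction restricts to $|t|^{3/2}$. Frobenius reciprocity therefore gives a non-zero linear form $\mathcal B$ on $\pi\otimes\overline\omega_m\otimes\overline\tau$ with two properties:

- it is invariant under all $n(0,y,b)$;
- it transforms under $\langle t\rangle$ by a character of absolute value $|t|^{3/2}$.

Consider the $R$-stable subspace $C_c^\infty(F_v^\times)$ of $\overline\omega_m$. The coinvariants of $C_c^\infty(F_v^\times)\otimes\overline\tau$ under $\{n_2(b)\}$ are the compactly supported sections of a sheaf on $F_v^\times$. By (3), the stalk at $\xi$ is the twisted Jacquet module of $\overline\tau$ for the character $\psi(m\xi^2b)$. Every stalk vanishes, because $\tau$ is not $(-m\xi^2)$-generic. Since $n_2(b)$ acts trivially on $\pi$, the form $\mathcal B$ vanishes on $\pi\otimes C_c^\infty(F_v^\times)\otimes\overline\tau$.

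So $\mathcal B$ factors through evaluation at $\xi=0$. This evaluation is invariant under $n(0,y,b)$. Hence $\mathcal B$ also factors through the unnormalised Jacquet modules of $\pi$ and $\overline\tau$.

On the three resulting factors, $\langle t\rangle$ acts through characters of absolute values $|t|^{1/2+s_i}$, $|t|^{1/2}$ and $|t|$. Thus $2+s_i=\frac32$ for some $i$. This contradicts $|s_i|<\frac12$. ∎

### 3.3. Rigidity on $\mathrm{SL}_2$

**Lemma 3.** *Let $c\in F^\times$, and let $f$ be a smooth vector of $L^2_{\rm cusp}([\mathrm{SL}_2])$. Assume that*

1. *every irreducible constituent $\tau$ not orthogonal to $f$ is $c$-generic at all $v\notin S$;*
2. *$f_c(g)=0$ for all $g\in\mathrm{SL}_2(\mathbb A^S)$.*

*If $a\in F^\times$ and $t\in F_S^\times$ satisfy $a=ct^2$ in $F_S$, then $f_a(\langle t\rangle^{-1})=0$.*

*Proof.* Write $f=\sum_\tau f^\tau$ for the spectral decomposition. It converges in every Sobolev norm, and all its terms are fixed by one compact open subgroup. Hence it converges uniformly on compact sets.

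Suppose that $f_a(\langle t\rangle^{-1})\ne0$. Choose $\tau$ with
$$(f^\tau)_a(\langle t\rangle^{-1})\neq0.\tag{4}$$
Then $\tau$ is globally $a$-generic. It is $c$-generic at the places of $S$, since $a/c$ is a square there. By hypothesis 1, it is $c$-generic at every place.

*Step 1: $\tau$ is globally $c$-generic.* Conjugating the functions in $\tau$ by a suitable diagonal element of $\mathrm{GL}_2(F)$ gives a globally $c$-generic cuspidal representation with the same local packets. By (Q3) it is isomorphic to $\tau$. By (Q4) it equals $\tau$.

The same two facts show that $\tau$ is the only globally $c$-generic constituent $\tau'$ with $\tau'^S\cong\tau^S$.

*Step 2: $(f^\tau)_c$ vanishes on $\mathrm{SL}_2(\mathbb A^S)$.* Let $P$ be the projection onto the $\tau^S$-isotypic subspace for $\mathrm{SL}_2(\mathbb A^S)$. It belongs to the von Neumann algebra generated by that group.

By the bicommutant theorem, finite linear combinations of translations by $\mathrm{SL}_2(\mathbb A^S)$ approximate $P$ on any finite set of vectors. Apply this to $f$ and its archimedean derivatives up to a fixed large order. Then average over a compact open subgroup of $\mathrm{SL}_2(\mathbb A^S)$ that fixes $f$.

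By the Sobolev inequality, $Pf$ is a limit, uniformly on compact sets, of linear combinations of $\mathrm{SL}_2(\mathbb A^S)$-translates of $f$. Hypothesis 2 shows that $(Pf)_c$ vanishes on $\mathrm{SL}_2(\mathbb A^S)$. By Step 1, $(Pf)_c=(f^\tau)_c$.

*Step 3: a contradiction.* On $\tau=\tau_S\otimes\tau^S$, the non-zero functional $h\mapsto h_c(1)$ factors as $\lambda_S\otimes\lambda^S$. By Step 2, the vector $(\lambda_S\otimes1)f^\tau\in\tau^S$ is killed by every translate of $\lambda^S$. Since $\tau^S$ is irreducible, this vector is zero.

The functional $h\mapsto h_a(\langle t\rangle^{-1})$ transforms under $n_2(b)$, for $b\in F_S$, by $\psi(at^{-2}b)=\psi(cb)$. By local uniqueness, it also factors through $\lambda_S\otimes1$. Hence it kills $f^\tau$, which contradicts (4). ∎

## 4. Proof of Theorem B

Let $\mathcal D$ be the set of $d\in F^\times$ that are squares in $F_S$. Throughout this section we assume, for a contradiction, that
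$$W_d(\varphi)=0\qquad\text{for all }\varphi\in\sigma\text{ and all }d\in\mathcal D.\tag{$*$}$$
We will construct a non-zero vector of $\sigma$ whose Fourier expansion vanishes.

### 4.1. Fourier coefficients

For $T\in\mathrm{Sym}_2(F)$, put
$$\varphi_T(g)=\int_{[\mathrm{Sym}_2]}\varphi(n(X)g)\,\psi(-\operatorname{tr}TX)\,dX .$$
Then $\varphi=\sum_T\varphi_T$. Writing $T[A]={}^tATA$, we have
$$\varphi_{T[A]}(g)=\varphi_T(M(A)g)\qquad(A\in\mathrm{GL}_2(F)).\tag{5}$$
All Fourier series below converge absolutely and locally uniformly, since $\varphi$ is smooth.

**Coefficients of rank one.** We claim that
$$\varphi_{\mathrm{diag}(m,0)}=0\qquad(\varphi\in\sigma,\ m\in\mathcal D).\tag{6}$$
By (5), we may consider $\mathrm{diag}(0,m)$ instead. The function $x\mapsto\varphi_{\mathrm{diag}(0,m)}(u(x)g)$ is $F$-periodic, again by (5). Its constant term contains the integral of $\varphi$ over $[H]$, so it vanishes by cuspidality. Its coefficient at $r\in F^\times$ is $W_m(\varphi)(M(\mathrm{diag}(r,1))g)$, which vanishes by $(*)$. This proves (6).

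**The isotropic coefficient.** Put $T_0=\left(\begin{smallmatrix}0&1/2\\1/2&0\end{smallmatrix}\right)$ and
$$Q(\varphi)(g)=\int_{[H]}\varphi\big(n(z,y,0)u(x)g\big)\,\psi(-x).$$
Expand this along $n_2(b)$. Since $W_0=0$ by cuspidality, we get
$$Q(\varphi)=\sum_{d\in F^\times}W_d(\varphi).\tag{7}$$

By (1) and (2), conjugation by $wn_2(b)$ preserves $H$, and
$$\text{the conjugate of }n(z,y,0)u(x)\text{ by }wn_2(b)\text{ has $u$-coordinate }y-bx.\tag{8}$$
For $r\in F$, it follows that
$$Q(\varphi)(wn_2(r)g)=\int_{[H]}\varphi\big(n(z,y,0)u(x)g\big)\,\psi(-y+rx).$$
Sum over $r$ and use Fourier inversion in $x$. Then replace $g$ by $n_2(b)g$ and integrate over $b\in F\backslash\mathbb A$. The result is
$$\varphi_{T_0}(g)=\int_{\mathbb A}Q(\varphi)(wn_2(b)g)\,db.\tag{9}$$

**Fourier–Jacobi coefficients.** Let $m\in F^\times$ and $\Phi\in\mathcal S(\mathbb A)$. Put $\theta_\Phi(j)=\sum_{\xi\in F}\omega_m(j)\Phi(\xi)$ and
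$$f^{\varphi,\Phi}(g)=\int_{[H]}\varphi(hg)\,\overline{\theta_\Phi(hg)}\,dh\qquad(g\in\mathrm{SL}_2(\mathbb A)).$$
Both factors are genuine, so this is a function on $[\mathrm{SL}_2]$. It is bounded, since cusp forms decrease rapidly and theta functions have moderate growth. Its derivatives are sums of functions of the same kind. It is therefore a smooth vector of $L^2([\mathrm{SL}_2])$.

Insert (3) into the $a$-th Fourier coefficient of $f^{\varphi,\Phi}$. The term $\xi$ of the theta series selects the index
$$\begin{pmatrix}m&m\xi\\m\xi&m\xi^2+a\end{pmatrix}=\mathrm{diag}(m,a)\left[\begin{pmatrix}1&\xi\\0&1\end{pmatrix}\right].$$
Apply (5), and combine the sum over $\xi$ with the integral over $x$. For every $a\in F$ this gives
$$(f^{\varphi,\Phi})_a(g)=\int_{\mathbb A}\varphi_{\mathrm{diag}(m,a)}(u(x)g)\,\overline{\omega_m(g)\Phi(x)}\,dx.\tag{10}$$
By (6), the function $f^{\varphi,\Phi}$ is cuspidal when $m\in\mathcal D$.

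### 4.2. Vanishing spreads from isotropic indices

For $T\in\mathrm{Sym}_2(F)$, define
$$\mathcal N(T)=\{\alpha\in V:\ (\alpha\otimes\alpha')_T(1)=0\text{ for all }\alpha'\in\sigma^S\}.$$
Let $A\in\mathrm{GL}_2(F)$, embedded in $\mathrm{GL}_2(F_S)$. The components of $A$ outside $S$ can be absorbed into $\alpha'$, so (5) gives
$$\mathcal N(T[A])=\sigma(M(A))^{-1}\mathcal N(T).\tag{11}$$

The following proposition is the key step. It extends one inclusion in (11) to a matrix that need not be rational.

**Proposition 4.** *Let $m\in\mathcal D$, $a\in F^\times$ and $t\in F_S^\times$, with $a=-mt^2$ in $F_S$. Then*
$$\sigma(\langle t\rangle)^{-1}\mathcal N(\mathrm{diag}(m,-m))\subset\mathcal N(\mathrm{diag}(m,a)).$$

*Proof.* Let $\alpha\in\mathcal N(\mathrm{diag}(m,-m))$. Choose $\beta,\Phi_S\in C_c^\infty(F_S)$ with $\int\beta\,\overline{\Phi}_S=1$.

Suppose that $\ell$ is a functional on $V$ satisfying
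$$\ell\circ\sigma(n(z,y,0))=\psi(mz)\,\ell\qquad(y,z\in F_S).\tag{12}$$
By (2), the functional $\ell\circ\sigma(u(x))$ transforms under $n(0,y,0)$ by $\psi(2mxy)$. Apply Lemma 1 to this subgroup, with $\Xi(x)=\beta(x)\sigma(u(-x))\alpha$. We obtain $\alpha^\natural\in V$ such that
$$\ell(\sigma(u(x))\alpha^\natural)=\beta(x)\,\ell(\alpha)\tag{13}$$
for all $x\in F_S$ and all $\ell$ satisfying (12).

For $\alpha'\in\sigma^S$ and $\Phi'\in\mathcal S(\mathbb A^S)$, let $f=f^{\varphi,\Phi}$ with $\varphi=\alpha^\natural\otimes\alpha'$ and $\Phi=\Phi_S\otimes\Phi'$. This function is cuspidal. By (10), (2), (3) and a change of variable,
$$f_a(\langle t\rangle^{-1})=C\int_{\mathbb A}\varphi_{\mathrm{diag}(m,a)}\big(\langle t\rangle^{-1}u(x)\big)\,\overline{\Phi(x)}\,dx,\qquad C\ne0 .$$

For each $\alpha''\in\sigma^S$, the functional $\eta\mapsto(\eta\otimes\alpha'')_{\mathrm{diag}(m,a)}(\langle t\rangle^{-1})$ on $V$ satisfies (12). So (13) evaluates the integral over $F_S$, and we get
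$$f_a(\langle t\rangle^{-1})=C\int_{\mathbb A^S}\Big(\sigma(\langle t\rangle)^{-1}\alpha\otimes\sigma(u(x))\alpha'\Big)_{\mathrm{diag}(m,a)}(1)\;\overline{\Phi'(x)}\,dx.\tag{14}$$

The same formula holds with $(a,t)$ replaced by $(-m,1)$. By the choice of $\alpha$, it gives $f_{-m}(1)=0$. Translating $f$ by $\mathrm{SL}_2(\mathbb A^S)$ only changes $\alpha'$ and $\Phi'$. Hence $f$ satisfies hypothesis 2 of Lemma 3, with $c=-m$.

Now let $\tau$ be a cuspidal constituent not orthogonal to $f$. Pairing Fourier–Jacobi coefficients with $\tau$ gives a non-zero $J(\mathbb A)$-invariant form on $\sigma\otimes\overline\omega_m\otimes\overline\tau$. For $v\notin S$, fixing suitable vectors away from $v$ gives a non-zero invariant form at $v$. By Lemma 2, $\tau_v$ is $(-m)$-generic. This is hypothesis 1 of Lemma 3.

Lemma 3 now shows that (14) vanishes for all $\alpha'$ and $\Phi'$. Take $\Phi'$ to be the characteristic function of a compact open subgroup on which $u(x)$ fixes $\alpha'$. This gives the assertion. ∎

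Put $T_1=\mathrm{diag}(1,-1)$. For $s,t\in F_S^\times$ and $x\in F_S$, put
$$A(s,t,x)=s\begin{pmatrix}1&0\\0&t\end{pmatrix}\begin{pmatrix}1&x\\0&1\end{pmatrix}.$$

**Corollary 5.** *Let $A=A(s,t,x)$. If $T=T_1[A]$ lies in $\mathrm{Sym}_2(F)$, then $\sigma(M(A))^{-1}\mathcal N(T_1)\subset\mathcal N(T)$.*

*Proof.* By (11), the space $\mathcal N(T_1)$ is stable under $\sigma(M(k))$ for $k\in\mathrm{SO}(T_1)(F)$. The group $\mathrm{SO}(T_1)$ is a split torus. By weak approximation and continuity, the same holds for all $k\in\mathrm{SO}(T_1)(F_S)$.

Since $T$ is rational, the three elements
$$m=T_{11}=s^2,\qquad x=T_{12}/m,\qquad a=\det T/m=-mt^2$$
lie in $F$. In particular, $m\in\mathcal D$.

The rational matrix $A_m=\frac12\left(\begin{smallmatrix}m+1&m-1\\m-1&m+1\end{smallmatrix}\right)$ satisfies $T_1[A_m]=mT_1$ and $\det A_m=m$. Thus $s^{-1}A_m\in\mathrm{SO}(T_1)(F_S)$, and therefore
$$\sigma(M(s1_2))^{-1}\mathcal N(T_1)=\sigma(M(A_m))^{-1}\mathcal N(T_1)=\mathcal N(\mathrm{diag}(m,-m)).$$
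Apply Proposition 4, and then apply (11) to the rational matrix $\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$. ∎

### 4.3. A vector that vanishes globally but not locally

Say that a functional on $V$ *has type* $T\in\mathrm{Sym}_2(F_S)$ if it transforms under $n(X)$ by $\psi(\operatorname{tr}TX)$.

**Proposition 6.** *There are a vector $\alpha\in\mathcal N(T_1)$ and a functional $\kappa$ of type $T_1$ such that $\kappa(\alpha)\ne0$.*

*Proof.* The forms $T_0$ and $T_1$ are equivalent over $F$. By (11), it suffices to prove the statement with $T_0$ in place of $T_1$.

By hypothesis 1 of Theorem B, there is a non-zero functional $\lambda$ on $V$ that transforms under $U(F_S)$ by $\psi(x+b)$. Choose $\alpha_0$ with $\lambda(\alpha_0)=1$. Choose $\beta_1\in C_c^\infty(F_S)$ supported in the open set $(F_S^\times)^2$, with $\beta_1(1)=1$.

Apply Lemma 1 to the subgroup $\{n_2(b)\}$, with $\Xi(d)=\beta_1(d)\alpha_0$. We obtain $\alpha_1$ with $\lambda(\alpha_1)=1$ and
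$$W_d(\alpha_1\otimes\alpha')(1)=\beta_1(d)\,W_d(\alpha_0\otimes\alpha')(1)\qquad(d\in F^\times,\ \alpha'\in\sigma^S).$$
The first factor on the right vanishes if $d\notin\mathcal D$. The second vanishes if $d\in\mathcal D$, by $(*)$. So (7) gives
$$Q(\alpha_1\otimes\alpha')(1)=0\qquad\text{for all }\alpha'\in\sigma^S.\tag{15}$$

Let $q$ be any functional on $V$ that transforms under $n(z,y,0)u(x)$ by $\psi(x)$. By (8),
$$q\circ\sigma(wn_2(b))\circ\sigma(u(x))=\psi(-bx)\;q\circ\sigma(wn_2(b)).\tag{16}$$
Choose $\beta_2\in C_c^\infty(F_S)$ with integral $1$. Apply Lemma 1 to the subgroup $\{u(x)\}$, with $\Xi(b)=\beta_2(b)\sigma(wn_2(b))^{-1}\alpha_1$. We obtain $\alpha$ such that
$$q(\sigma(wn_2(b))\alpha)=\beta_2(b)\,q(\alpha_1)\tag{17}$$
for all such $q$ and all $b\in F_S$.

This applies to the functionals $q(\eta)=Q(\eta\otimes\alpha')(1)$. By (15) and (17), the integrand in (9) vanishes identically when $\varphi\in\alpha\otimes\sigma^S$ and $g=1$. Hence $\alpha\in\mathcal N(T_0)$.

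Finally, define
$$\kappa(\eta)=\int_{F_S}\lambda(\sigma(wn_2(b))\eta)\,db\qquad(\eta\in V).$$
We check convergence using (16) with $q=\lambda$. Smoothness of $\eta$ confines the non-archimedean part of $b$ to a compact set. Differentiating (16) in $x$ shows that multiplying the integrand by a polynomial in the archimedean part of $b$ amounts to replacing $\eta$ by a derivative. By moderate growth, the integrand is bounded by a fixed power of $1+\|b\|$ times a continuous seminorm of $\eta$. It therefore decreases rapidly, and $\kappa$ is continuous.

By (8) and translation in $b$, the functional $\kappa$ has type $T_0$. By (17), $\kappa(\alpha)=\lambda(\alpha_1)=1$. ∎

### 4.4. The contradiction

Take $\alpha$ and $\kappa$ from Proposition 6. The map $(s,t,x)\mapsto T_1[A(s,t,x)]$ is a local analytic isomorphism at $(1,1,0)$. On a neighbourhood $\Omega$ of $T_1$ in $\mathrm{Sym}_2(F_S)$, we can therefore write $T=T_1[A_T]$. Here $A_T$ has the form $A(s,t,x)$, depends analytically on $T$, and satisfies $A_{T_1}=1$.

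Shrink $\Omega$ so that $M(A_T)$ lifts continuously to the metaplectic group, with value $1$ at $T_1$. Choose $\beta_3\in C_c^\infty(\Omega)$ with $\beta_3(T_1)=1$. Apply Lemma 1 to the subgroup $\{n(X)\}$, with
$$\Xi(T)=\beta_3(T)\,\sigma(M(A_T))^{-1}\alpha,$$
extended by zero outside $\Omega$. Call the resulting vector $\alpha^*$. Then $\kappa(\alpha^*)=\kappa(\alpha)\ne0$, so $\alpha^*\neq0$.

For every $T\in\mathrm{Sym}_2(F)$, Corollary 5 shows that $\Xi(T)\in\mathcal N(T)$. Hence, for every $\alpha'\in\sigma^S$,
$$(\alpha^*\otimes\alpha')_T(1)=(\Xi(T)\otimes\alpha')_T(1)=0 .$$
Summing over $T$ gives $(\alpha^*\otimes\alpha')(1)=0$.

Since $\alpha'$ is arbitrary, each automorphic form $\alpha^*\otimes\alpha'$ vanishes on the inverse image of $G(F)G(\mathbb A^S)$. This set is dense, by weak approximation for $\mathrm{Sp}_4$. So $\alpha^*\otimes\alpha'=0$ for every $\alpha'$, contradicting $\alpha^*\ne0$.

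Thus $(*)$ is false, and Theorem B is proved. ∎

## 5. Proof of Theorem A

We first find one character. Apply (Q1) to $\Pi\otimes\chi_0$. It gives a cuspidal $\sigma$ with this parameter that is $1$-generic at every place.

Enlarge $S$ so that it contains the archimedean places and so that, outside $S$, the component $\sigma_v$ is the unramified quotient prescribed by the parameter. The Jacquet–Shalika bound [JS] gives $|s_i|<\frac12$ there. By Theorem B, $\sigma$ is globally $d$-generic for some $d$ that is a square at every place of $S$. By (Q2), the character $\chi=\chi_0\chi_d$ has the required properties.

To get infinitely many characters, enlarge $S$ so that $\Pi$ is unramified outside it. Let $\Pi_i$ be a cuspidal summand, of degree $n_i$. For $v\notin S$ and any quadratic $\chi_v$,
$$\varepsilon(\tfrac12,\Pi_{i,v}\otimes\chi_v,\psi_v)=\chi_v(-1)^{n_i/2}.$$
Since $\prod_v\chi_v(-1)=1$, the root number of $\Pi_i\otimes\chi$ depends only on the components of $\chi$ in $S$.

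Choose $r$ finite places outside $S$. By weak approximation, there are $2^r$ quadratic characters that agree with $\chi_0$ on $S$ and have pairwise different restrictions to these $r$ places. Each satisfies the root number hypothesis. Apply the first part to each of them, with the $r$ places added to $S$. We obtain $2^r$ distinct characters with non-zero central value. Since $r$ is arbitrary, the theorem follows. ∎

## 6. Proof of Theorem C

Let $\pi$ be the representation of $\mathrm{PGSp}_4(\mathbb A_{\mathbb Q})$ generated by $\mathbf f$. Its finite components are generic, $\mathbf f$ is a pure tensor of local newvectors, and $\Pi$ has conductor $N$ [Sc, RS1]. For $k\ge3$, the representation $\Pi$ is regular algebraic and self-dual, so it is tempered by [Ca].

**Lemma 7.** *For an admissible pair, $B(D_1,D_2)\ne0$ if and only if $L(\frac12,\Pi\otimes\chi_{D_1})L(\frac12,\Pi\otimes\chi_{D_2})\ne0$.*

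*Proof.* Let $K=\mathbb Q(\sqrt\Delta)$, and let $\Lambda=\chi_{D_1}\circ N_{K/\mathbb Q}$ be the genus character. It is unramified, and its automorphic induction is $\chi_{D_1}\boxplus\chi_{D_2}$.

Fix one index $T$ in the sum defining $B(D_1,D_2)$. The torus of proper similitudes of $T$ is $K^\times$. Its maximal compact subgroup at each prime lies in the local paramodular group. The classes in the sum form a torsor under the class group of $K$ [GKZ, §I.1].

The usual unfolding (see [DPSS, §3.3]) therefore expresses $B(D_1,D_2)$ as a non-zero multiple of the $(T,\Lambda)$-Bessel period of the adelisation of $\mathbf f$. Here the archimedean vector is translated by an element of $\mathrm{GL}_2(\mathbb R)^+$ carrying $T$ to a scalar matrix.

For tempered $\pi$, Furusawa and Morimoto [FM, Corollary 1.1] prove that the Bessel period is non-zero on $\pi$ if and only if the central value is non-zero and all local Bessel functionals exist. Local Bessel functionals are unique up to scalars [RS2, JSZ]. So it remains to check that, at each place, one exists and is non-zero on our vector.

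*Primes $p\nmid N$.* The form $T$ has fundamental discriminant, and $\pi_p$ and $\Lambda_p$ are unramified. The spherical vector is then a test vector [Su], [DPSS, §2.2].

*Primes $p\mid N$.* The middle coefficient $r$ of $T$ is a unit. By Hensel's lemma, a matrix in $\mathrm{GL}_2(\mathbb Z_p)$ with upper right entry in $N\mathbb Z_p$ carries $T$ to $T_0$. Such a matrix fixes the newvector.

For $T_0$ and unramified $\Lambda_p$, the Bessel functional is the normalised Novodvorsky integral $Z(s,W)/L(s,\pi_p)$ at a suitable $s$, composed with a Weyl element of the paramodular group [RS2]. For the suitably scaled newvector, $Z(s,W)=L(s,\pi_p)$ [RS1, Theorem 7.5.4]. So the functional is non-zero on it.

*The real place.* Any non-zero Fourier coefficient of $\mathbf f$ gives a functional on $\pi_\infty$ of positive definite type. By the holomorphic Fourier expansion, it is non-zero on every $\mathrm{GL}_2(\mathbb R)^+$-translate of the lowest weight vector. Transport it to type $T$ and average over the compact group $\mathrm{SO}(T)(\mathbb R)$, which fixes our vector. This gives the required functional. ∎

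Put $\varepsilon=\varepsilon(\frac12,\Pi)$. For a fundamental discriminant $D$ prime to $N$,
$$\varepsilon(\tfrac12,\Pi\otimes\chi_D)=\varepsilon\,\chi_D(N).\tag{18}$$
Indeed, the primes dividing $N$ contribute the factor $\chi_D(N)$. Every other prime has local root number $\chi_{D,p}(-1)^2=1$. The archimedean parameter is unchanged by the sign character.

If $\varepsilon=-1$ and $N$ is a square, then (18) and Lemma 7 show that all the sums vanish.

Otherwise, weak approximation gives a positive fundamental discriminant prime to $N$ for which (18) equals $1$. Theorem A then gives $D_1>0$, prime to $N$, with $L(\frac12,\Pi\otimes\chi_{D_1})\ne0$.

Choose a quadratic character $\chi_0$ that is odd at infinity, agrees with $\chi_{D_1}$ at all $p\mid N$, and is trivial at all $p\mid D_1$. By (18), $\Pi\otimes\chi_0$ has root number $1$. Theorem A gives infinitely many $D_2<0$ with these local components and with $L(\frac12,\Pi\otimes\chi_{D_2})\neq0$. Each pair $(D_1,D_2)$ is admissible, so Lemma 7 proves part 1.

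If $L(\frac12,\Pi)\ne0$, we may take $D_1=1$ in this argument. If $L(\frac12,\Pi)=0$, then Lemma 7 shows that every $B(1,\Delta)$ vanishes. This proves part 2. ∎
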